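# The existential theory of mapping class groups and braid groups is decidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an algorithm that decides whether a finite system of equations and inequations, with constants, has a solution in the mapping class group of a surface. The surface is part of the input. In particular, Makanin's decidability theorems for free groups hold for all braid groups. It follows that quasipositivity of braids and of links is decidable, and so is Stein fillability of a contact 3-manifold given by a planar open book.

## 1. Introduction

### Previous results

Makanin proved that one can decide whether a system of equations and inequations has a solution in a free group [Mak]. His process underlies the implicit function theorem of Kharlampovich and Myasnikov [KM] and their work on Tarski's problems. A central question since then has been which groups admit such an algorithm.

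Algorithms are known for hyperbolic groups [RS, Dah, DG] and for right-angled Artin groups [DM]. Systems of equations are also decidable in central extensions of hyperbolic groups [Lia] and in groups that are virtually direct products of hyperbolic groups [CHR]. On the other hand, they are undecidable in a group of the form $F_3\rtimes F_2$ [GL].

Among mapping class groups, these results cover only the smallest cases, such as the braid group $B_3$. For larger surfaces, algorithms were known for special equations, such as the conjugacy equation. To our knowledge, the general problem was open for every $B_n$ with $n\ge4$ and for every closed surface of genus at least two, even without inequations.

One family of quadratic equations has received particular attention. A braid is *quasipositive* if it is a product of conjugates of the standard generators. Orevkov decided quasipositivity for 3-braids, for braids of exponent sum two, and for 4-braids of exponent sum three [Ore]. A general solution was announced in the 2004 preprint [Ben], but the later literature treats the problem as open. Kegel and Ren list it as open in September 2026, and reduce the corresponding problem for links to it [KR].

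### New results

Let $S$ be a connected oriented surface of genus $g$ with $b$ boundary components and $p$ punctures. Elements of $\mathrm{Mod}(S)$ preserve orientation, fix the boundary pointwise, and may permute the punctures. We assume $3g-3+b+p\ge1$. The remaining groups are virtually abelian or $\mathrm{SL}_2(\mathbb Z)$, where the result is known.

**Theorem A.** *There is an algorithm which, given $S$ and a finite system of equations and inequations with constants in $\mathrm{Mod}(S)$, decides whether the system has a solution. The variables may be required to lie in given cosets of finite-index subgroups.*

*Thus the existential theory with constants is decidable for every mapping class group, every braid group, and every finite-index subgroup of these groups.*

**Corollary B.** *It is decidable whether a given braid is quasipositive, and whether a given oriented link is quasipositive.*

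**Corollary C.** *It is decidable whether the contact 3-manifold supported by a given planar open book is Stein fillable.*

**Corollary D.** *Commutator length is computable in $\mathrm{Mod}(S)$. Given $k$, it is decidable whether a given mapping class is a product of $k$ positive Dehn twists.*

We obtain no useful complexity bound, and we do not address the full first-order theory.

### Method

The proof is an induction on the complexity of the surface, with two steps.

1. **Compression (§5).** Any solution can be replaced by one that moves a base curve a computably bounded distance in the curve graph. Variables supported in given proper subsurfaces keep their values.
2. **Descent (§6).** An element of bounded displacement is a bounded product of elements supported in proper subsurfaces. Conditions on such products can be rewritten as conditions inside the subsurfaces.

Compression follows the strategy of Rips–Sela [RS] and Dahmani–Guirardel [DG], using the cylinders that Dahmani and Fujiwara built in the curve graph [DF]. The curve graph is locally infinite, so the resulting words lie in an alphabet of unbounded size. We fold this alphabet to a bounded one, in the spirit of Diekert–Lohrey [DL]. We then recover inequations by substituting generic large powers, as in the Merzlyakov and big-powers arguments of [KM]. The use of regular languages of local quasi-geodesics comes from [Dah]. Descent uses a ping-pong argument modelled on Clay–Leininger–Mangahas [CLM].

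## 2. Conventions and quoted results

Let $Y$ be a compact connected oriented surface of genus $g$ with $b$ boundary components, and suppose $\xi(Y)=3g-3+b\ge1$. A *curve* is an isotopy class of essential non-peripheral simple closed curves. The curve graph $\mathcal C(Y)$ has metric $d$. When $\xi(Y)=1$ it is the Farey graph. In all cases, adjacent curves intersect at most twice.

Parametrize the boundary components. We use four groups.

- $M=M(Y)$ consists of the orientation-preserving mapping classes that permute the boundary components, respecting the parametrizations.
- $P=P(Y)\le M$ is the finite-index subgroup fixing the boundary pointwise.
- $T\cong\mathbb Z^b$ is generated by the boundary twists. It is central in $P$, and $M$ permutes its basis.
- $G=M/T$ is the mapping class group of the interior of $Y$.

Fix a base curve $o$ and put $|g|=d(o,go)$. We call this the *norm* of $g$.

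**Convention.** *Bounded* means bounded by a number computable from the data of the statement being proved. Finitely many universal constants are built into the algorithm.

We use routine algorithms on triangulated surfaces without comment. These compare mapping classes and subsurfaces, compute intersection numbers and stabilizers of filling systems, and list configurations of bounded size up to homeomorphism. For standard facts on mapping class groups see [FM].

We quote the following results.

**(Q1)** Curve graphs are $\delta$-hyperbolic for a universal $\delta$ [MM, HPW]. The action of $G$ is acylindrical with computable constants [Bow, Web]. That is, given $R$, one can compute $R'$ and $n$ such that at most $n$ elements move each of two curves at distance at least $R'$ by at most $R$. Distances in $\mathcal C(Y)$ and stable lengths of pseudo-Anosov elements are computable [Web]. For the Farey graph these facts are classical.

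**(Q2)** [Bow, Web] Let $\xi(Y)\ge2$. Suppose $c$ lies on a geodesic $[a,b]$, at distance more than $r+10\delta+1$ from both ends. The tight geodesics from the $r$-ball about $a$ to the $r$-ball about $b$ together meet the $2\delta$-ball about $c$ in at most $K_0^{\xi(Y)}$ curves. The constant $K_0$ is universal.

**(Q3)** [DF, §1, especially Definition 1.3 and Theorem 1.9] Let $\xi(Y)\ge2$ and let $F\subset G$ be finite. There are $G$-equivariant sets of curves $\mathrm{Cyl}(x,y)=\mathrm{Cyl}(y,x)$ with the following properties.

- (a) $\mathrm{Cyl}(x,y)$ contains a geodesic $[x,y]$ and lies in its $2\delta$-neighbourhood.
- (b) Each curve of $\mathrm{Cyl}(x,y)$ at distance more than $\mu$ from $x$ and $y$ is the midpoint of a tight geodesic of length $\mu$ whose ends lie within $\mu/20$ of $[x,y]$. Here $\mu>1000\delta$ is universal.
- (c) Let $g_1g_2g_3=1$ with $g_i\in F$, and let $x,y,z$ be $o,\ g_1o,\ g_1g_2o$ in any order. Then $\mathrm{Cyl}(x,y)$ and $\mathrm{Cyl}(x,z)$ agree in the ball of radius $(y|z)_x-\kappa$ about $x$.

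Here $(y|z)_x$ is the Gromov product. The constant $\kappa$ is explicit in terms of $\#F$, $\delta$ and the bound in (Q2), so it is computable.

**(Q4)** [DG] There is an algorithm which, given a presentation of a virtually free group and a system of equations with rational constraints, decides whether the system has a solution. A rational constraint requires a variable to be represented by a word in a given regular language.

We also use the effective local-to-global principle for quasi-geodesics in hyperbolic spaces [CDP, Ch. 3].

## 3. Slices

Write $\bar A$ for the reverse of a sequence $A$.

**Proposition 1.** *Let $F\subset G$ be finite. There is a number $\lambda$, computable from $Y$ and $\#F$, and for each $g\in F$ a possibly empty sequence $\sigma(g)=(S_1,\dots,S_r)$ of disjoint nonempty finite sets of curves, called slices, with the following properties.*

**(S1)** *Put $S_0=\{o\}$ and $S_{r+1}=\{go\}$. For $u\in S_i$ and $v\in S_j$,*
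$$|i-j|/\lambda-\lambda\le d(u,v)\le\lambda|i-j|+\lambda .$$

**(S2)** *If $g_1g_2g_3=1$ with $g_i\in F$, there are decompositions $\sigma(g_i)=A_i\,C_i\,g_i(\bar A_{i+1})$, with indices mod 3, in which each $C_i$ has at most $\lambda$ terms.*

*Proof.* Suppose $\xi(Y)\ge2$. We use the Rips–Sela slicing, as in [DF]. Let $E(x,y)$ be $\mathrm{Cyl}(x,y)$ with the $\mu$-balls about $x$ and $y$ removed. Put $t(u)=d(x,u)$.

By (Q3)(a), $d(u,v)$ and $|t(u)-t(v)|$ differ by at most $8\delta$ on $E(x,y)$. Also, $t$ takes every integer value strictly between $\mu$ and $d(x,y)-\mu$. By (Q3)(b) and (Q2) with $r=\mu/5$, it takes each value a bounded number of times.

For $u,v\in E(x,y)$, write $u\ll v$ if $t(u)<t(v)$ and $d(u,v)>100\delta$. Put
$$h(u)=\#\{v:v\ll u\}-\#\{v:u\ll v\}.$$
The slices are the nonempty level sets of $h$, in increasing order, and $\sigma(g)$ is the sequence obtained from $(x,y)=(o,go)$. Exchanging $x$ and $y$ reverses $\ll$, and hence reverses the sequence.

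If $t(v)-t(u)\ge200\delta$, then $h(v)>h(u)$. So $t$ varies by less than $200\delta$ on a slice, and the order of the slices agrees with $t$ up to this error. Together with the bounds on the fibres of $t$, this gives (S1).

Suppose $E(x,y)$ and $E(x,z)$ agree in the $R$-ball about $x$. On the $(R-200\delta)$-ball their functions $h$ differ by a constant. So their slice sequences agree for as long as the slices lie in the $(R-600\delta)$-ball. Now (Q3)(c) and (S1) give (S2), after increasing $\lambda$.

Suppose $\xi(Y)=1$. List in order the Farey edges that separate $x$ from $y$. Consecutive edges share a vertex. The slices are these shared vertices, taken as singletons, with repetitions deleted. Consecutive slices span a separating edge, and a path between two slices must meet every such edge lying between them. This gives (S1).

Given a third vertex $z$, the list of edges has three consecutive parts: those separating $x$ from both $y$ and $z$, those with endpoint $z$, and those separating $y$ from both $x$ and $z$. Consecutive edges of the middle part all share the same vertex $z$. This gives (S2). ∎

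## 4. Finite subgroups and generic elements

Let $\mathcal T$ be the Teichmüller space of the interior of $Y$. For a finite subgroup $H\le G$, the fixed set $\mathrm{Fix}(H)\subset\mathcal T$ is nonempty [Ker]. It is a closed connected submanifold, namely the Teichmüller space of the quotient orbifold. The order of $H$ is bounded, by the Hurwitz bound.

Let $H^+$ be the pointwise stabilizer of $\mathrm{Fix}(H)$. It is a finite group that contains $H$ and has the same fixed set. Call $H$ *full* if $H=H^+$. Since $H\le K$ implies $H^+\le K^+$, an intersection of full subgroups is full.

**Lemma 2.** *One can compute a finite list $\mathcal K$ of finite subgroups of $G$, and a function $r$, with the following properties. Let $H\le G$ be finite, and suppose every element of $H$ moves a curve $a$ by at most $R$.*

1. *$H=gKg^{-1}$ for some $K\in\mathcal K$ and some $g$ with $d(a,go)\le r(R)$.*
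2. *Every element of $H^+$ moves $a$ by at most $r(R)$.*
3. *If $\mathrm{Fix}(H)$ is a point and $H$ also moves a curve $b$ by at most $R$, then $d(a,b)\le r(R)$.*

*Proof.* Realize $H$ by isometries of a complete finite-area hyperbolic metric, and realize curves by geodesics. We begin with a variant of the surgery argument of [HPW].

A *triple crossing* of distinct curves $a,b$ is a union $a'\cup b'$ of subarcs with exactly three common points. It does not lie in a disc or a once-punctured disc. In the first case it would lift to $\mathbb H^2$, where two geodesics meet at most once. In the second it would lift to $\mathbb H^2/\langle z\mapsto z+1\rangle$. But lifts of simple closed geodesics are then semicircles of diameter at most 1, and one such semicircle crosses at most two integer translates of another.

Hence some curve is homotopic to an edge loop in the graph $a'\cup b'$. There are only finitely many such graphs up to homeomorphism of the surface, so the loop can be chosen of bounded length. Call such a curve *short* for the triple crossing. Two curves represented by bounded loops in a common graph of bounded size have bounded intersection number, and hence bounded distance.

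We claim that a short curve $c$ satisfies $d(a,c)\le C\,d(a,b)$, where $C$ is computable from $Y$. We use induction on $d(a,b)$, which is at least 2. Let $e$ be the neighbour of $b$ on a geodesic from $b$ to $a$. It meets $b'$ at most twice.

- If $e$ meets $a'$ at most twice, then the graph $a'\cup b'\cup e$ has bounded size. So $d(c,e)$ is bounded.
- Otherwise choose a subarc $e'$ meeting $a'$ exactly three times. The graph $a'\cup b'\cup e'$ has bounded size. So $c$ is at bounded distance from a short curve for $a'\cup e'$, and induction applies.

This proves the claim.

Next we find an $H$-invariant graph $\Gamma$ of bounded size, containing a bounded loop that represents a curve $c$ with $d(a,c)\le CR$. If $i(a,ha)\le2$ for all $h\in H$, take $\Gamma=Ha$ and $c=a$. Otherwise choose a minimal subarc $a'\subset a$ that meets some translate $ha'$, with $ha\ne a$, in at least three points. By minimality it meets each such translate in at most four points. So $\Gamma=Ha'$ has bounded size. It contains a triple crossing of $a$ and $ha$, and the claim provides $c$.

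By triangulating the quotient orbifold, extend $\Gamma$ to an $H$-invariant triangulation with the punctures among its vertices. Its size is bounded in terms of $Y$ alone. List the possibilities for the triangulation, the group and the loop, up to homeomorphism. Let $\mathcal K$ consist of the groups in this list. This proves (1).

Making the triangles equilateral defines a point $p\in\mathrm{Fix}(H)$. At $p$ the curve $c$ has bounded extremal length, because a bounded subdivision contains an embedded annulus with core $c$. Recall that $i(u,v)^2\le\mathrm{Ext}_p(u)\,\mathrm{Ext}_p(v)$ [GM]. Since $H^+$ fixes $p$, it moves $c$ a bounded distance. This proves (2). In (3), the curves constructed from $a$ and from $b$ have bounded extremal length at the same point, so they are at bounded distance. ∎

Write $f^+$ and $f^-$ for the attracting and repelling points of a pseudo-Anosov element $f$ in the boundary of $\mathcal C(Y)$.

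**Lemma 3.** *Given a finite $H\le G$ with $\dim\mathrm{Fix}(H)>0$, one can compute a sequence $f_1,f_2,\dots$ of pseudo-Anosov elements of $P$, with pairwise disjoint pairs of fixed points, such that:*

1. *each $f_j$ commutes with the preimage of $H$ in $M$;*
2. *an element of $G$ fixing two of the points $f_j^+$ lies in $H^+$.*

*Proof.* We first show that there are $H$-invariant multicurves $A,B$ that together fill and satisfy $\mathrm{Stab}(A)\cap\mathrm{Stab}(B)\le H^+$.

By Baire's theorem some $p\in\mathrm{Fix}(H)$ has stabilizer exactly $H^+$. Take a nonzero quadratic differential on the quotient orbifold at $p$. Approximate its two foliations by weighted simple closed curves. By the Gardiner–Masur homeomorphism between quadratic differentials and filling pairs of measured foliations [GM], these curves determine a point $p'\in\mathrm{Fix}(H)$ close to $p$.

Let $A$ and $B$ be the preimages of the two curves. The group $H$ is transitive on the components of each, so the weights are constant on each. Therefore $\mathrm{Stab}(A)\cap\mathrm{Stab}(B)$ fixes $p'$. By proper discontinuity, it lies in $H^+$ once $p'$ is close enough to $p$.

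Such a pair can be found by search. Indeed, $\mathrm{Stab}(A)\cap\mathrm{Stab}(B)$ is a computable finite group containing $H$. It lies in $H^+$ exactly when its fixed set has the same dimension as $\mathrm{Fix}(H)$.

Let $\tau_A,\tau_B\in P$ be the products of the Dehn twists about the components of $A$ and of $B$. Put
$$f_j=\tau_A^{\,j}(\tau_A\tau_B^{-1})\tau_A^{-j}.$$
Property (1) is clear. By Thurston's construction [FM, §14.1], the $f_j$ are affine pseudo-Anosov maps of one flat surface, whose horizontal and vertical cylinders have cores $A$ and $B$. A nontrivial power of the parabolic $\tau_A$ preserves no pair of non-horizontal directions. So the pairs of fixed points are distinct, and hence disjoint.

An element fixing $f_j^+$ is either pseudo-Anosov with fixed points $f_j^\pm$, or periodic and preserves both measured foliations of $f_j$. If it also fixes $f_l^+$ for some $l\ne j$, it is of the second kind. It is then an automorphism of the flat surface with derivative $\pm1$. So it preserves $A$ and $B$, and lies in $H^+$. ∎

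**Lemma 4 (big powers).** *Given a finite set $\Phi$ of pseudo-Anosov elements and numbers $R,m$, one can compute $n_0$ such that*
$$|h_0\varphi_1^nh_1\cdots\varphi_k^nh_k|>m$$
*whenever $n\ge n_0$, $k\ge1$, $\varphi_i\in\Phi^{\pm1}$, $|h_i|\le R$, and $\varphi_i^-\ne h_i\varphi_{i+1}^+$ for $1\le i<k$.*

*Proof.* By (Q1), the orbits of $o$ under elements of $\Phi$ are quasi-geodesics with computable constants. By the local-to-global principle, it suffices to bound $(\varphi_i^{-n}o\,|\,h_i\varphi_{i+1}^no)_o$ independently of $n$. We use the argument of [BF, Proposition 6].

Put $\alpha=\varphi_i^{-1}$ and $\beta=h_i\varphi_{i+1}h_i^{-1}$. If the Gromov product is large, their quasi-axes fellow travel in the same direction along a long segment. On this segment, $\alpha^j$ and $\beta$ act as translations, up to a bounded error independent of $j$. So for all $j$ up to a prescribed number, the commutators $[\alpha^j,\beta]$ move two distant points of the segment by a bounded amount.

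Once the segment exceeds a computable length, acylindricity forces two of these commutators to coincide in $G$. Then $\beta$ commutes with a nontrivial power of $\alpha$, so they have the same fixed points. They translate in the same direction, so $\alpha^+=\beta^+$. This contradicts the hypothesis. ∎

## 5. Compression

**Theorem 5.** *Given $Y,k,m,q$, one can compute $B$ with the following property. Let $F\subset M$ have at most $k$ elements, and let $N\le M$ have index at most $q$. Then there is a map $F\to M$, $g\mapsto g'$, such that:*

1. *if $g_1g_2g_3=1$ with $g_i\in F$, then $g_1'g_2'g_3'=1$;*
2. *$g'=g$ if $|g|\le m$, and $m<|g'|\le B$ otherwise;*
3. *$g'\in gN$.*

Throughout the proof, bounds depend only on $Y,k,m,q$. Apply Proposition 1 to the image of $F$ in $G$. Let $\nu$ be a computable common multiple of the orders of all finite subgroups of $G$.

### Step 1. A graph with finite stabilizers

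Let $\ell$ be a large bounded integer, chosen below. A *window* is a $G$-translate of a run of $\ell$ or $\ell+1$ consecutive slices of some $\sigma(g)$, considered up to reversal.

For large $\ell$, a window $w$ contains two curves that fill, so its stabilizer $H_w$ is finite. An element of $H_w$ either preserves every slice of $w$ or reverses $w$. Put $[w]=H_w^+\cdot w$. These classes partition the set of windows, and the stabilizer of $[w]$ is $H_w^+$.

Adjoin a free orbit $G\cdot *$ of auxiliary vertices. If $\sigma(g)$ has at least $\ell$ slices, list its windows in order:
$$w_1=(S_1,\dots,S_\ell),\quad w_2=(S_1,\dots,S_{\ell+1}),\quad w_3=(S_2,\dots,S_{\ell+1}),\quad\dots$$
Let $\gamma_g$ be the path $*,[w_1],[w_2],\dots,g*$. If $\sigma(g)$ has fewer than $\ell$ slices, adjoin a further free orbit $G\cdot *_g$ of auxiliary vertices and let $\gamma_g$ be the path $*,\ *_g,\ g*$.

Let $X$ be the simple graph formed by all translates of these paths. The group $G$ acts on $X$ with finite vertex stabilizers. It acts without inversions, since the two ends of an edge lie in different orbits. The number of orbits of edges is finite, but it is not bounded.

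**Claim 1.** *One can compute $\ell$ so that:*

- *(a) the vertices $[w_1],[w_2],\dots$ of each $\gamma_g$ are distinct;*
- *(b) the stabilizer of each edge $\{[w_j],[w_{j+1}]\}$ is full, and its fixed set has positive dimension.*

*Proof.* The slices of $\sigma(g)$ are distinct, so we have the following.

(†) An element $h$ of finite order cannot satisfy $hS_i=S_{i+s}$, with $s\ne0$, for more than $\nu|s|$ consecutive indices $i$.

(a) Suppose $w'=hw$, where $h\in H_w^+$ and $w\ne w'$ are windows of $\sigma(g)$. Then $h$ acts on the indices of $w$ by a translation or a reflection of $\mathbb Z$. The group $H_w$ moves the curves of a middle slice of $w$ by at most $2\lambda$. By Lemma 2(2) and (S1), every such $h$ moves a middle index by at most $D=\lambda(r(2\lambda)+\lambda)$. The number $D$ does not depend on $\ell$.

If $H_w$ preserves every slice of $w$, the same bound holds for every index of $w$. For $\ell>D+1$ this forces $h$ to be a translation. Otherwise we can multiply $h$ by an element of $H_w$ to make it a translation. In both cases we get a translation by $s$ with $0<|s|\le D$. For $\ell>\nu D$ this contradicts (†).

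(b) Let $w,w'$ be consecutive windows. The edge stabilizer $H_w^+\cap H_{w'}^+$ is full. Suppose its fixed set is a point. Then $\mathrm{Fix}(H_w)$ and $\mathrm{Fix}(H_{w'})$ both equal that point, so $H_w^+=H_{w'}^+$.

For large $\ell$, Lemma 2(3) shows that $H_w$ cannot preserve both end slices of $w$. So $H_w$ contains an element reversing $w$. Likewise $H_{w'}$ contains an element reversing $w'$. Their product lies in the finite group $H_w^+$ and shifts indices by one. This contradicts (†). ∎

Let $g_1g_2g_3=1$ be a relation in $F$. By (S2), removing backtracking from the loop $\gamma_{g_1}\cdot g_1\gamma_{g_2}\cdot g_1g_2\gamma_{g_3}$ gives a path of the form $a\,c\,\bar a$, where $c$ is a loop of bounded length.

Call an orbit of edges *special* if it occurs in one of these loops $c$, occurs in some $\gamma_g$ with $|g|\le m$, or meets an auxiliary vertex. Call an orbit of vertices *special* if it meets a special edge. The number of special orbits is bounded.

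### Step 2. Lifting to a virtually free group

Put $T'=\frac1\nu T$. Let $M'\supset M$ be the extension of $G$ by $T'$ obtained by pushing out along $T\to T'$.

For finite $K\le G$, the map $H^2(K,T)\to H^2(K,T')$ is zero, because $\nu$ annihilates $H^2(K,T)$. So each $K\in\mathcal K$ lifts to $M'$. Fix one lift of each and identify $K$ with it. Since $T'$ is a permutation module, $H^1(H,T')=0$ for every finite $H$. So any two lifts of $H$ are conjugate by an element of $T'$.

Let $\theta:M'\to Q$ be the quotient by the normal core of $N\cap P$ in $M'$. The order of $Q$ is bounded, and $\theta(g)$ determines how $g$ acts on $T'$.

Attach to a vertex $[w]$ the curves occurring in the windows of its class. Attach the curve $ho$ to the auxiliary vertices $h*$ and $h*_g$. By (S1) and Lemma 2(2), these sets have bounded diameter, and the sets of adjacent vertices are at bounded distance. By Lemma 2(1), each vertex orbit $i$ has a representative $v_i$ whose stabilizer $K_i$ belongs to $\mathcal K$ and whose curves are at bounded distance from $o$.

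Each edge orbit $e$ has a representative running from some $v_i$ to some $g_ev_j$, and $|g_e|$ is bounded. Put $H_e=K_j\cap g_e^{-1}K_ig_e$ in $G$. Since lifts of $H_e$ are conjugate, we can lift $g_e$ to $M'$ so that it conjugates $H_e\le K_j$ into $K_i$ inside $M'$.

Take disjoint copies of the groups $K_i$ and form
$$V=\big\langle\, K_i,\ t_e\ \big|\ t_eht_e^{-1}=g_ehg_e^{-1}\ \ (h\in H_e)\,\big\rangle ,$$
where $g_ehg_e^{-1}$ is read in the copy $K_i$. Let $\pi:V\to M'$ be the identity on each $K_i$ and send $t_e$ to $g_e$.

As usual in Bass–Serre theory, paths give elements of $V$. Write the vertices of a path as $h_0v_{i_0},\dots,h_sv_{i_s}$. In $G$, each $h_{j-1}^{-1}h_j$ has the form $kg_e^{\pm1}k'$ with $k\in K_{i_{j-1}}$ and $k'\in K_{i_j}$. The product of the corresponding words $kt_e^{\pm1}k'$ depends only on the path and on $h_0,h_s$. It respects concatenation, and it is unchanged by translation or by removing backtracking.

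For $\gamma_g$, with $h_0=1$ and $h_s=g$, we obtain a word $W_g$ in which vertex-group elements alternate with letters $t_e^{\pm1}$. Then
$$g=\pi(W_g)\,\tau_g\qquad\text{for some }\tau_g\in T'.\tag{1}$$
For each relation $\mathsf R$ of the form $g_1g_2g_3=1$ in $F$, we have in $V$
$$W_{g_1}W_{g_2}W_{g_3}=U_{\mathsf R}\,C_{\mathsf R}\,U_{\mathsf R}^{-1}.\tag{2}$$
Here $C_{\mathsf R}$ has bounded length, all its edge letters are special, and $\pi(C_{\mathsf R})\in T'$.

The images of $o$ under the prefixes of $W_g$ follow the slices of $\sigma(g)$ at bounded distance. So by (S1) there is a bounded $\lambda'$ such that every subword $U$ of $W_g$ satisfies
$$|\pi(U)|\ge \operatorname{length}(U)/\lambda'-\lambda'.\tag{3}$$

### Step 3. Folding to a bounded alphabet

Give each special vertex orbit its own *label*. Label each other vertex orbit $i$ by the group $K_i\in\mathcal K$. The *type* of a non-special edge orbit $e$ consists of:

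- the labels of its two ends;
- the subgroup $H_e\le K_j$ and the map $H_e\to K_i$;
- the element $\theta(g_e)$.

The numbers of labels and of types are bounded.

Define a group $V'$ as follows. It has one vertex group for each label. It has the letters $t_e$ for special $e$, with their relations. For each type it has three *new* letters $a,b,c$, each satisfying the relations of $t_e$ for that type. Thus $V'$ is obtained from a free product of finite groups by HNN extensions over finite subgroups. It is virtually free, and its presentation has bounded size.

Call the vertex-group elements and the special letters $t_e^{\pm1}$ *old*. The map $\pi$ still makes sense on words in old letters. For $s\in\{a,b,c\}$ of the type of $e$, put $H(s)=H_e$ and $H(s^{-1})=g_eH_eg_e^{-1}$.

Choose distinct positive integers $n_e$ for the non-special edge orbits. Define a homomorphism $\rho:V\to V'$ by identifying vertex groups with the same label, keeping the special letters, and putting
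$$\rho(t_e)=(ab^{-1})^{n_e}\,c\,(a^{-1}b)^{n_e}$$
for non-special $e$. This respects the relations, since $a^{-1}b$ centralizes $H(c)$ and $ab^{-1}$ centralizes $H(c^{-1})$.

Define $\theta':V'\to Q$ to be $\theta\pi$ on old letters and $\theta(g_e)$ on $a,b,c$. Then $\theta'\rho=\theta\pi$.

Call a word in old letters *long* if it has length at least $L$ and all its subwords of length at most $L$ satisfy (3). By the local-to-global principle, we can choose a bounded $L$ such that, for every long $U$, the norm $|\pi(U)|$ exceeds $m$ and exceeds the norm of every element of every group in $\mathcal K$.

Call a word *admissible* if it is long, or if it contains a new letter and satisfies the following condition.

> In every subword $sUs^{-1}$, where $s$ is a new letter or its inverse and $U$ is a possibly empty word in old letters, either $U$ is long, or $U$ has length less than $L$ and $\pi(U)\notin H(s)$ in $G$.

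In both alternatives, $\pi(U)\notin H(s)$ in $G$. Admissibility can be tested by an automaton that remembers the last $L$ letters, the last new letter, and a bounded amount of further data. So the admissible words form a regular language with an automaton of bounded size.

Let $F_0$ consist of those $g\in F$ for which either $|g|\le m$, or $W_g$ has length less than $L$ and only special edge letters. For $g\in F_0$, the word $\rho(W_g)$ is a word of bounded length in old letters.

**Claim 2.** *For $g\notin F_0$, the element $\rho(W_g)$ is represented by an admissible word.*

*Proof.* If all edge letters of $W_g$ are special, then $\rho(W_g)$ is long by (3). Otherwise substitute the words $\rho(t_e)$ into $W_g$.

A subword $sUs^{-1}$ can arise only from a subword $t_eUt_{e'}^{-1}$ or $t_e^{-1}Ut_{e'}$ of $W_g$, where $e$ and $e'$ are non-special and of the same type. Consider the first form; the second is symmetric. By (3), the subword violates admissibility only if $\pi(U)\in H_e$ in $G$. Assume that this holds.

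Suppose $U$ contains an edge letter. Then both ends of the corresponding subpath of $\gamma_g$ are special vertices. They have the same label, so they lie in the same orbit, and they are of the form $hv_j$ and $h\pi(U)v_j$. These coincide because $\pi(U)\in K_j$. This contradicts Claim 1(a).

So $U$ is an element of $H_e$. If $e=e'$, then $\gamma_g$ backtracks, which again contradicts Claim 1(a). Hence $n_e\ne n_{e'}$, and in $V'$
$$c\,(a^{-1}b)^{n_e}\,U\,(b^{-1}a)^{n_{e'}}c^{-1}=c\,(a^{-1}b)^{n_e-n_{e'}}\,U\,c^{-1}.$$
On the right, no two successive new letters are inverse to each other. Each such replacement takes place between two consecutive occurrences of letters $c^{\pm1}$, so the replacements do not interfere with one another. Making all of them gives an admissible word. ∎

### Step 4. A short solution

Consider the following system over $V'$, in unknowns $x_g$ and $y_{\mathsf R}$:

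- $x_{g_1}x_{g_2}x_{g_3}=y_{\mathsf R}\,\rho(C_{\mathsf R})\,y_{\mathsf R}^{-1}$ for each relation $\mathsf R$;
- $x_g=\rho(W_g)$ for $g\in F_0$;
- $x_g$ is represented by an admissible word for $g\notin F_0$;
- $\theta'(x_g)=\theta\pi(W_g)$ and $\theta'(y_{\mathsf R})=\theta\pi(U_{\mathsf R})$.

By (2) and Claim 2, this system has a solution. The presentation, the equations and the automata all have bounded size.

There are only finitely many systems of that size over groups of this form, and we can list them. By (Q4) we can decide which of them are solvable. For each solvable one we find a solution by search, together with words witnessing the constraints. The greatest length that occurs is computable.

Hence our system has a solution $(x_g,y_{\mathsf R})$ in which every $x_g$ with $g\notin F_0$ is an admissible word of bounded length. Fix such a solution.

### Step 5. Generic specialization

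Choose a representative $e$ of each type. By Claim 1(b), $H_e$ is full and Lemma 3 applies to it. It is a subgroup of a member of $\mathcal K$, so it comes from a computable finite list.

For each new letter $s$ of this type, we will choose two terms $\varphi_s,\psi_s$ of the sequence given by Lemma 3. Let $n$ be a multiple of $|Q|$. Define $\pi':V'\to M'$ to be $\pi$ on old letters, and put
$$\pi'(s)=g_e\,\varphi_s^{\,n}\,\psi_s^{-n}.$$
The elements $\varphi_s,\psi_s$ commute with $T'$ and with the preimage of $H_e$ in $M$. So they commute with $H_e\le M'$, and $\pi'$ is a homomorphism. Moreover $\theta\pi'=\theta'$.

Suppose the word $x_g$ contains new letters. Then
$$\pi'(x_g)=h_0\,(\alpha_1^n\beta_1^{-n})\,h_1\cdots(\alpha_r^n\beta_r^{-n})\,h_r .$$
Here $(\alpha_i,\beta_i)$ is $(\varphi_s,\psi_s)$ for an occurrence of $s$, and is $(\psi_s,\varphi_s)$ for an occurrence of $s^{-1}$. The $h_i$ have bounded norm and do not depend on the choices. To apply Lemma 4 we need
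$$\alpha_i^-\ne\beta_i^-\qquad\text{and}\qquad\beta_i^+\ne h_i\alpha_{i+1}^+ .\tag{4}$$

Choose the elements $\varphi_s,\psi_s$ one at a time. A condition in (4) that involves two different choices excludes at most one value of the later choice. A condition involves the same choice twice only at a subword $sUs^{-1}$ or $s^{-1}Us$. There, admissibility gives $h_i\notin H_e=H_e^+$, so by Lemma 3(2) the condition again excludes at most one value.

The total number of conditions is bounded. So all choices can be made from bounded initial segments of the sequences. Lemma 4 now gives a bounded $n$ such that $|\pi'(x_g)|>m$ whenever $x_g$ contains a new letter. The same inequality holds when $x_g$ is long. In all cases $|\pi'(x_g)|$ is bounded.

Put $g'=\pi'(x_g)\tau_g$. By (1), $g'=g$ for $g\in F_0$, so part 2 of the theorem holds. We have $\theta(g')=\theta(g)$, so $g'\in gN\subset M$. This is part 3.

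For part 1, take a relation $\mathsf R$ and move the elements $\tau_{g_i}$ to the right:
$$g_1g_2g_3=\pi(U_{\mathsf R})\,\pi(C_{\mathsf R})\,\pi(U_{\mathsf R})^{-1}\,\tau,$$
$$g_1'g_2'g_3'=\pi'(y_{\mathsf R})\,\pi(C_{\mathsf R})\,\pi'(y_{\mathsf R})^{-1}\,\tau .$$
The same $\tau\in T'$ appears in both lines, because $\pi(W_g)$ and $\pi'(x_g)$ act identically on $T'$. Also $\pi(C_{\mathsf R})\in T'$, and $\pi(U_{\mathsf R})$ and $\pi'(y_{\mathsf R})$ act identically on $T'$. So the two products are equal. This proves Theorem 5. ∎

## 6. Descent to subsurfaces

### The inductive language

A *sort* is an annulus or a surface $Y$ as in §2, with one model for each homeomorphism type. The annulus has $\xi=-1$ and $P=\mathbb Z$. A variable of sort $Y$ ranges over $P(Y)$.

An *inclusion* $\iota:Z\to Y$ is an orientation-preserving $\pi_1$-injective embedding. It induces a homomorphism $\iota_*:P(Z)\to P(Y)$. Either $\iota$ is isotopic to a homeomorphism, or $\xi(Z)<\xi(Y)$. In the second case we call $\iota$ *proper*.

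A *term* of sort $Y$ is a product of constants from $P(Y)$ and *letters* $\iota_*(z)^{\pm1}$, where $z$ is a variable. A letter is *proper* if its inclusion is proper. A *condition* of sort $Y$ on a term $w$ has one of three forms:

- **(E)** $w=1$;
- **(D)** $d(\alpha,w\beta)\ge m$, for given curves $\alpha,\beta$ and a given $m$;
- **(F)** $w$ has a given image under a given homomorphism from $P(Y)$ to a finite group.

For the annulus, $|z|$ denotes absolute value and (D) is replaced by $|w|\ge m$. Constants can always be moved to the right of a term, since $c\,\iota_*(z)=(c\iota)_*(z)\,c$.

**Lemma 6.** *Given $Y$ and $m$, one can compute finitely many terms of sort $Y$, with only proper letters, such that every $g\in P(Y)$ with $|g|\le m$ is a value of one of them.*

*Proof.* For the annulus, take the constants of absolute value at most $m$.

Otherwise choose representatives of the finitely many $P$-orbits of curves, including $o$. Choose representatives $(u,cu')$ of the finitely many orbits of oriented edges, where $u,u'$ are representative curves and $c\in P$. A path of length $j\le m$ from $o$ to $go$ gives
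$$g=s_0c_1s_1\cdots c_js_j,$$
where each $c_i$ is one of the chosen constants and each $s_i$ stabilizes a representative curve.

The stabilizer of a curve has a subgroup of index at most two that preserves both sides of the curve. This subgroup is the product of the images of $P(Z)$ over the complementary components $Z$. A pair of pants can be replaced by its three boundary annuli. Substituting these expressions gives the required terms. ∎

### Ping-pong

Fix $Y$ with $\xi(Y)\ge1$. A *domain* is the image of a proper inclusion, other than a peripheral annulus. Two domains are:

- *nested* if one is isotopic into the other, which includes an annulus parallel to a boundary component of the other;
- *independent* if they can be made disjoint and are not nested;
- *overlapping* otherwise, in which case the boundary of each cuts the other.

A curve *cuts* $Z$ if it cannot be made disjoint from $Z$, and otherwise it *misses* $Z$. Let $d_Z$ denote the subsurface projection distance [MM]. There is a universal $C_0$ with the following properties.

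**(P1)** If $u,v$ cut $Z$ and $i(u,v)\le2$, then $d_Z(u,v)\le C_0$ [MM].

**(P2)** Suppose $Z,Z'$ overlap, $u$ cuts $Z'$, and $d_{Z'}(u,\partial Z)>C_0$. Then $u$ cuts $Z$ and $d_Z(u,\partial Z')\le C_0$. This is Behrstock's inequality [Beh], with Leininger's uniform constant [Man].

**(P3)** If $y$ is supported in a domain independent of $Z$, then $y$ preserves $Z$, and $d_Z(u,yu)\le C_0$ for every $u$ cutting $Z$.

Property (P3) is clear when $Z$ is not an annulus. When $Z$ is an annulus, $y$ fixes pointwise both its core and some curve crossing the core. So $y$ fixes an arc in the annular cover, and therefore changes twisting by a universally bounded amount.

Let $Z_1,\dots,Z_k$ be a sequence of domains. Let $\prec$ be the partial order generated by the relations $i\prec j$ for $i<j$ with $Z_i,Z_j$ not independent. A *covering pair* is a pair $i\prec j$ with no index strictly between them in this order. Call the sequence *reduced* if the domains of every covering pair overlap.

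Any linear extension of $\prec$ is reached by swapping independent neighbours. Such swaps do not change a product $y_1\cdots y_k$ with $y_i$ supported in $Z_i$. Every covering pair is adjacent in some linear extension.

Suppose each $Z_i$ comes with an inclusion $\iota_i$. Call $y_i=\iota_{i*}(z_i)^{\pm1}$ *$n$-large* if $|z_i|\ge n$.

**Lemma 7.** *Given a reduced sequence, curves $\alpha,\beta$, a constant $c\in P$ and a number $m$, one can compute $n$ such that the following hold for all $n$-large $y_1,\dots,y_k$.*

1. *If $k\ge1$, then $y_1\cdots y_k\notin cT$.*
2. *If $d(\alpha,y_1\cdots y_k\beta)<m$, then $d(\alpha,y_1'\cdots y_k'\beta)<m$ for all $y_i'$ supported in $Z_i$.*

*Proof.* In this proof, bounds are independent of $n$. Say that a curve is *controlled in $Z_j$* if it cuts $Z_j$ and its projection is at bounded distance from a fixed base point of the curve graph of $Z_j$. If $u$ and $v$ are controlled in $Z_j$, then $d_{Z_j}(u,y_j^{\pm1}v)$ is at least $n$ minus a bounded number.

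We first prove the following for large $n$.

(∗) *Let $u$ be a given curve that cuts $Z_j$ for every $\prec$-maximal $j$. Then for every $j$, the curve $u_j=y_{j+1}\cdots y_ku$ is controlled in $Z_j$.*

We use downward induction on $j$. If $j$ is maximal, this follows from (P3). Otherwise let $l>j$ be the first index with $Z_l$ not independent of $Z_j$. Then $j\prec l$ is a covering pair, so the two domains overlap. By induction $u_l$ is controlled in $Z_l$, so $d_{Z_l}(y_lu_l,\partial Z_j)>C_0$. By (P2), $y_lu_l$ is controlled in $Z_j$. By (P3), so is $u_j=y_{j+1}\cdots y_{l-1}y_lu_l$. This proves (∗).

(1) Choose $u$ cutting every $Z_j$. By (∗), the curve $y_1\cdots y_ku$ cuts $Z_1$, and its projection is far from the base point. For large $n$ it therefore differs from the fixed curve $cu$. Since $T$ acts trivially on curves, (1) follows.

(2) If $j$ is maximal and $\beta$ misses $Z_j$, delete the index $j$. Do the same if $j$ is minimal and $\alpha$ misses $Z_j$. This changes neither of the two distances, and the sequence stays reduced. Repeat for as long as possible. Then (∗) applies to $\beta$, and it applies to $\alpha$ with the inverse product.

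Put $p_j=y_1\cdots y_j$ and $W_j=p_{j-1}Z_j$. Swapping independent neighbours does not change the domains $W_j$. Let $\alpha=v_0,\dots,v_s=p_k\beta$ be a path with $s<m$. By (∗), the distance
$$d_{W_j}(\alpha,p_k\beta)=d_{Z_j}\big(p_{j-1}^{-1}\alpha,\ y_j\,y_{j+1}\cdots y_k\beta\big)$$
is large. By (P1), some $v_t$ misses $W_j$. Let $t(j)$ be the least such $t$.

We claim that $t(i)\le t(j)$ for every covering pair $i\prec j$. Reorder so that $j=i+1$. Then
$$d_{W_i}(\alpha,\partial W_j)=d_{Z_i}(p_{i-1}^{-1}\alpha,\ y_i\,\partial Z_j)$$
is large. If $t(j)<t(i)$, then $v_0,\dots,v_{t(j)}$ all cut $W_i$, and the last of them is disjoint from $\partial W_j$. So (P1) bounds this distance, a contradiction.

We may therefore reorder so that $t$ is nondecreasing. Let $q_t$ be the product of the $y_j$ with $t(j)=t$. Put $a_t=(q_0\cdots q_{t-1})^{-1}v_t$.

The curve $a_t$ misses the first domain of block $t$, so it is fixed by the first factor of $q_t$. It then misses the second domain, and so on. Thus $a_t$ misses every $Z_j$ with $t(j)=t$, and it is fixed by $q_t$. It follows that $a_0=\alpha$, $a_s=\beta$, and $d(a_t,a_{t+1})=d(v_t,v_{t+1})\le1$.

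Define $q_t'$ from the $y_j'$ in the same way. It also fixes $a_t$. So the curves $q_0'\cdots q_t'a_t$ form a path of length at most $s$ from $\alpha$ to $y_1'\cdots y_k'\beta$. ∎

**Proposition 8.** *Let $\xi(Y)\ge1$. A condition of sort $Y$ with only proper letters is effectively equivalent to a finite disjunction of finite systems of conditions whose sorts have smaller $\xi$. These systems may contain new, existentially quantified variables.*

*Proof.* A condition (F) is a finite disjunction of conjunctions of conditions (F) on its individual variables. So consider a condition (E) or (D) on a term $w$.

Letters supported in peripheral annuli are central. So we can write
$$w=y_1\cdots y_k\,\tau\,c,$$
where $y_i=\iota_{i*}(z_i)^{\pm1}$ has domain $Z_i$, the term $\tau$ is a product of peripheral letters, and $c$ is a constant.

We build a finite tree. Each node carries an expression of this form, together with side conditions of smaller sort under which the expression equals $w$. There are two moves.

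*Merge.* If the sequence of domains is not reduced, some covering pair is nested. Make it adjacent. One of its two inclusions factors through the other, say $\iota_j=\iota_i\circ\eta$. Replace the two letters by $\iota_{i*}(z)$, where $z$ is a new variable. Record the equation $z=z_i^{\pm1}\eta_*(z_j)^{\pm1}$, with the appropriate signs and order.

*Split.* If the sequence is reduced, compute $n$ from Lemma 7. Use the constant $c^{-1}$ in case (E), and the curves $\alpha,c\beta$ in case (D). Create the following children.

- One child is a leaf. It records $|z_i|\ge n$ for all $i$.
- For each $i$, and each term $E$ that Lemma 6 gives for the sort of $z_i$ and the bound $n$, there is a child that records $z_i=E$ and substitutes $E$ into the $i$-th letter.

Along a branch, each move that does not create a leaf either removes a letter or replaces a letter by finitely many letters of smaller $\xi$. So the multiset of the numbers $\xi(Z_i)$ decreases in the multiset order, which is well founded. The tree is finitely branching, hence finite.

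By Lemma 6, every assignment of the original variables extends to satisfy the side conditions of some leaf. It remains to express the original condition at a leaf.

In case (E) with $k\ge1$, the condition is false by Lemma 7(1). With $k=0$, it reads $\tau c=1$. This is false unless $c\in T$, and in that case it is a system of linear equations in annular variables.

In case (D), Lemma 7(2) shows that the condition has the same truth value for all $n$-large tuples. We find this value by computing one such tuple and one distance. ∎

## 7. Proofs of the main results

**Theorem 9.** *It is decidable whether a finite system of conditions (E), (D), (F), of arbitrary sorts, has a solution.*

*Proof.* Let $Y$ be a sort of maximal $\xi$ in the system. If $Y$ is the annulus, the problem belongs to Presburger arithmetic and is decidable. Otherwise we eliminate $Y$.

Variables of sort $Y$ occur only in conditions of sort $Y$. They occur there as $cx^{\pm1}c^{-1}$ with $c\in M(Y)$. After splitting into cases, we may assume that each condition (F) concerns a single variable. Let $N\le P(Y)$ be the intersection of the kernels occurring in the conditions (F) of sort $Y$.

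A proper letter fixes a known curve, so its norm is bounded independently of its value. Choose $m$ at least as large as these bounds and the norms of all constants and conjugators. Require also that $m\ge m_0+d(o,\alpha)+d(o,\beta)$ for each condition $d(\alpha,w\beta)\ge m_0$ of sort $Y$.

Suppose the system has a solution. Regard each term of sort $Y$ as a word in constants from $M(Y)$, proper letters and variables of sort $Y$. Let $F$ consist of $1$, the values of all these symbols, the values of all prefixes of these words, and their inverses. The size of $F$ is bounded in terms of the system.

Apply Theorem 5. Replace the value $x$ of each variable of sort $Y$ by $x'$, and leave all other variables unchanged. Parts 1 and 2 of that theorem show that a term with old value $w$ has new value $w'$. So conditions (E) still hold. Conditions (D) still hold because either $w'=w$ or $|w'|>m$. Conditions (F), and membership in $P(Y)$, are preserved by part 3.

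Thus a solvable system has a solution in which all variables of sort $Y$ have norm at most a computable number. Substitute for these variables the terms given by Lemma 6, in all possible ways and with fresh variables. The original system is solvable exactly when one of the resulting systems is.

In the resulting systems, every condition of sort $Y$ has only proper letters. Proposition 8 removes these conditions. We have eliminated the sort $Y$ and introduced only sorts of smaller $\xi$. There are finitely many sorts below any given complexity, so the procedure terminates. ∎

**Proof of Theorem A.** Let $Y$ be obtained from $S$ by replacing the punctures by boundary components. Then $\mathrm{Mod}(S)=M_S/T_0$. Here $M_S$ is the subgroup of $M(Y)$ fixing the original boundary, and $T_0\le T$ is generated by the twists about the new boundary components.

Write each variable as $xc$, where $x\in P(Y)$ and $c$ runs through coset representatives of $P(Y)$ in $M_S$. In each case, every word becomes a term of sort $Y$ times a constant. If that constant is not in $P(Y)$, the word is nontrivial. Otherwise the word is a term $w$. Coset constraints become conditions (F). It remains to express $w\in T_0$ and $w\notin T_0$.

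The first is an equation with extra annular variables. For the second, fix curves $\alpha_1,\dots,\alpha_r$ that fill $Y$. Their common stabilizer in $P(Y)$ is a computable finite union of cosets $cT$. So $w\notin T_0$ if and only if one of the following holds:

- $d(\alpha_j,w\alpha_j)\ge1$ for some $j$;
- $w$ lies in one of these cosets other than $T$;
- $w$ is a product of boundary twists, with nonzero exponent at some component of $\partial S$.

Each alternative is expressed by conditions (E) and (D). Theorem 9 applies. ∎

**Proof of Corollary B.** For $n\ge3$, the group $B_n$ is the mapping class group of the $n$-punctured disc. A braid $\beta$ of exponent sum $e$ is quasipositive exactly when $e\ge0$ and the equation
$$x_1\sigma_1x_1^{-1}\cdots x_e\sigma_1x_e^{-1}=\beta$$
has a solution. Theorem A decides this, uniformly in $n$. The case $n\le2$ is trivial.

Kegel and Ren [KR] compute from an oriented link a finite list of braids, such that the link is quasipositive exactly when one of these braids is. This gives the statement for links. ∎

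**Proof of Corollary D.** Membership in the commutator subgroup is decidable from a finite presentation. For an element $h$ of that subgroup, test $h=[x_1,y_1]\cdots[x_k,y_k]$ for $k=0,1,2,\dots$ until a solution exists.

Positive Dehn twists fall into finitely many computable conjugacy classes. So being a product of $k$ of them is a finite disjunction of equations. ∎

**Proof of Corollary C.** By Wendl's theorem [Wen], a planar open book supports a Stein fillable contact structure exactly when its monodromy is a product of positive Dehn twists about homotopically nontrivial simple closed curves.

For each pair of boundary components of the page, cap off all the others with discs. This gives a homomorphism to $\mathbb Z$, the mapping class group of the annulus. It sends a positive twist to 1 if the curve separates the pair, and to 0 otherwise.

The sum of these homomorphisms is at least 1 on every nontrivial positive twist. So its value on the monodromy bounds the length of any positive factorization, and Corollary D applies. Pages with at most three boundary components have free abelian mapping class groups generated by boundary twists, and there the question is immediate. ∎
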